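\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Polynomial maps between spheres and Bernstein--Szeg\H{o} denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wood showed in 1968 that an odd-dimensional sphere has polynomial self-maps of every Brouwer degree. We prove the same for even-dimensional spheres, where the nonzero even degrees were missing. Degree $d$ is attained by polynomials of degree at most $2|d|$. We also prove that if $n,k\ge2$ and some polynomial map $S^n\to S^k$ is nonconstant, then a smooth map $S^n\to S^k$ is a $C^\infty$ limit of polynomial maps exactly when it is homotopic to a polynomial map. Consequently, polynomial self-maps of $S^n$ are dense among smooth ones for every $n\ge 2$. The constructions apply the Szeg\H{o} mapping along the meridians of the sphere. This gives reflections with a Bernstein--Szeg\H{o} denominator in a single variable, which is then cleared by a Fej\'er--Riesz factorization.
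\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{se1}

\subsection{Polynomial maps between spheres}\label{ss1.1}
Let $S^n$ be the unit sphere in $\R^{n+1}$. A map $F:S^n\to S^k$ is \emph{polynomial} if its components are restrictions of real polynomials. Its \emph{algebraic degree} is the least possible maximum of the degrees of these polynomials. The condition
\begin{equation}\label{1.1}
F_0(x)^2+\cdots+F_k(x)^2=1\qquad\text{for }x\in S^n
\end{equation}
is very restrictive. On the circle it leaves only the maps $z\mapsto cz^d$, and Wood \cite{Wood} proved that every polynomial map $S^n\to S^{n-1}$ is constant when $n$ is a power of two. Further results on homotopy classes of polynomial maps are due to Baum \cite{Baum} and Loday \cite{Loday}; see \cite[Chapter 13]{BCR} for an account.

Much more is known for \emph{regular} maps, whose components may have denominators that do not vanish on the sphere. Bochnak and Kucharz showed that regular self-maps of $S^n$ realize all degrees \cite{BK1}. They also showed that a smooth map between spheres can be approximated by regular maps as soon as it is homotopic to one \cite{BK2}.

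\subsection{Degrees and approximation}\label{ss1.2}
We ask whether the denominators are needed.
\begin{enumerate}[(I)]
\item Is every continuous map $S^n\to S^n$ homotopic to a polynomial map?
\item Which smooth maps $S^n\to S^k$ are limits of polynomial maps?
\end{enumerate}
Wood \cite{Wood} answered (I) affirmatively for odd $n$ and left the even case open. Maps of every odd degree were later constructed by Golasi\'nski and G\'omez Ruiz \cite{GG} on $S^2$, and by Turiel \cite{Turiel} on all even-dimensional spheres. To our knowledge, no polynomial map of nonzero even degree has been known on an even-dimensional sphere, not even a map $S^2\to S^2$ of degree two.

The maps in \cite{Wood,Turiel} are homogeneous, and homogeneous maps cannot supply the missing degrees. Indeed, for even $n$ a map with $F(-x)=F(x)$ has degree zero, and a map with $F(-x)=-F(x)$ has odd degree by Borsuk's theorem. Our first theorem completes the answer to (I).

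\begin{Theorem}\label{th1.1}
Let $n\ge2$ be even and let $d$ be a nonzero integer. There is a polynomial map $S^n\to S^n$ of Brouwer degree $d$ and algebraic degree at most $2|d|$.
\end{Theorem}

The second theorem reduces (II) to a question about homotopy classes. It is the polynomial counterpart of the result of \cite{BK2} quoted above.

\begin{Theorem}\label{th1.2}
Let $n,k\ge2$, and suppose that there is a nonconstant polynomial map $S^n\to S^k$. For a smooth map $f:S^n\to S^k$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $f$ is a limit of polynomial maps $S^n\to S^k$ in the $C^\infty$ topology.
\item $f$ is homotopic to a polynomial map.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{co1.3}
Polynomial maps are dense in $C^\infty(S^n,S^k)$ whenever $k\ge n\ge2$, and also for $(n,k)=(3,2)$.
\end{Corollary}

In particular, every continuous self-map of $S^n$, $n\ge2$, is a uniform limit of polynomial self-maps. By Wood's theorem, polynomial maps $S^n\to S^k$ are constant for $n\ge4$ and $k\le3$. Hence (II) is now settled for $n\ge 2$ and the targets $S^2$ and $S^3$. For $4\le k<n$ we do not determine which homotopy classes contain polynomial maps, or when nonconstant polynomial maps exist.

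Our constructions loosely resemble the way in which Geronimo and Iliev \cite{GI} study Bernstein--Szeg\H{o} weights in the plane. They freeze one variable and apply the one-dimensional theory on each fibre. The outcome depends polynomially on the frozen variable, so a one-variable Fej\'er--Riesz factorization finishes the work. They also extend the Szeg\H{o} mapping to two variables. We borrow the idea of reducing to a factorization in one variable, though none of their theorems is invoked.

Here the fibres are the meridians of the sphere. Applying the Szeg\H{o} mapping on each of them gives a polynomial vector $v$ such that $|v|^2=\Phi$ is a Bernstein--Szeg\H{o} denominator in one variable. The reflection along $v$ is rational with denominator $\Phi$. A Fej\'er--Riesz factorization in that variable then produces a polynomial unit vector whose reflection is again polynomial. For Theorem~\ref{th1.1} we take the borderline denominator $\Phi=2(1+t)$, which vanishes at an endpoint of $[-1,1]$ and changes the parity of the degree. For Theorem~\ref{th1.2} we take a strictly positive $\Phi$ and obtain, on every $S^n$ with $n\ge2$, a polynomial self-map that is neither even nor odd.

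Two further ingredients have earlier sources. Identities of the form \eqref{2.4} with $\alpha=\beta$ underlie the maps of odd degree in \cite{GG,Turiel}, and such identities are also solved by spectral factorization in quantum signal processing \cite{GSLW}. The Lie algebra argument in Section~\ref{se5} adapts the proof by Pressley and Segal that polynomial loops are dense in a semisimple loop group \cite[Section 3.5]{PS}.

Section~\ref{se2} contains the one-variable statements, and Section~\ref{se3} transfers the Szeg\H{o} mapping to the sphere. Theorem~\ref{th1.1} is proved in Section~\ref{se4}, where we also construct the map without parity. Theorem~\ref{th1.2} and Corollary~\ref{co1.3} are proved in Section~\ref{se5}. Section~\ref{se6} gives explicit formulas.

\subsection{Notations}\label{ss1.3}
\begin{itemize}
\item $\ip{\cdot}{\cdot}$ and $|\cdot|$ are the real Euclidean inner product and norm, also on $\C^m=\R^{2m}$.
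\item $\deg F$ is the Brouwer degree of a self-map $F$ of a sphere.
\item For $v\ne0$, the reflection along $v$ is $s_v=I-2vv^T/|v|^2$.
\item For $Q\in\C[t]$, $|Q|^2$ is the real polynomial that equals $|Q(t)|^2$ for real $t$.
\item Identities between polynomials on $\R^{n+1}$, and divisibility, refer to their restrictions to $S^n$.
\end{itemize}

\section{One-dimensional Bernstein--Szeg\H{o} denominators}\label{se2}

Put $z=e^{i\theta}$ and $t=\cos\theta$. The Szeg\H{o} mapping assigns to a Laurent polynomial $q$ with real coefficients the two real polynomials
\begin{equation}\label{2.1}
a(t)=\frac{q(z)+q(1/z)}{2},\qquad b(t)=\frac{q(z)-q(1/z)}{z-1/z}.
\end{equation}
Since $q(e^{i\theta})=a(t)+ib(t)\sin\theta$, they satisfy
\begin{equation}\label{2.2}
a(t)^2+(1-t^2)\,b(t)^2=q(z)q(1/z)=:\Phi(t).
\end{equation}
If $\Phi$ is positive on $(-1,1)$ and has at most simple zeros at $\pm1$, then $\sqrt{1-t^2}/\Phi(t)$ is a Bernstein--Szeg\H{o} weight; see \cite[Section 2.6]{Szego} and \cite[Section 2]{GI}. We need three cases:
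\begin{subequations}\label{2.3}
\begin{align}
&q=z^j, && a=T_j,\quad b=U_{j-1}, && \Phi=1,\label{2.3a}\\
&q=1+z, && a=1+t,\quad b=1, && \Phi=2(1+t),\label{2.3b}\\
&q=1+\tfrac12(z-1/z), && a=b=1, && \Phi=2-t^2.\label{2.3c}
\end{align}
\end{subequations}
Here $T_j$ and $U_{j-1}$ are the Chebyshev polynomials.

We use the Fej\'er--Riesz lemma in its form for the real line. A real polynomial of degree $2m$ that is positive on $\R$ equals $|Q|^2$ for some $Q\in\C[t]$ of degree $m$; it suffices to choose one root from each conjugate pair. The next two lemmas apply this to obtain sums of squares equal to $1$ in which one term has a prescribed divisor.

\begin{Lemma}\label{le2.1}
Let $\alpha$ and $\beta$ be odd positive integers. There are $A\in\R[t]$ of degree $\alpha+\beta-1$ and $Q\in\C[t]$ of degree $(\alpha+\beta-2)/2$ such that
\begin{equation}\label{2.4}
A(t)^2+(1-t)^\alpha(1+t)^\beta\,|Q(t)|^2=1 .
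\end{equation}
Moreover, $Q$ has no real zeros, $A$ is strictly increasing, $A(\pm1)=\pm1$, and $1-A$ vanishes to order $\alpha$ at $t=1$.
\end{Lemma}

\begin{proof}
Set
\[
A(t)=-1+c\int_{-1}^t(1-u)^{\alpha-1}(1+u)^{\beta-1}\,du,
\]
with $c>0$ chosen so that $A(1)=1$. Both exponents are even, so $A$ is strictly increasing on $\R$. Hence the only real zero of $1-A$ is $t=1$, of order $\alpha$, and the only real zero of $1+A$ is $t=-1$, of order $\beta$. The polynomials $(1-A)/(1-t)^\alpha$ and $(1+A)/(1+t)^\beta$ are therefore positive on $\R$. Their product has degree $\alpha+\beta-2$, and we write it as $|Q|^2$.
\end{proof}

\begin{Lemma}\label{le2.2}
Let $\Phi\in\R[\sigma]$ be positive on $[0,\infty)$. There are $P\in\C[\sigma]$ without real zeros and $R\in\R[\sigma]$ divisible by $\Phi$ and positive on $(0,\infty)$ such that
\begin{equation}\label{2.5}
(1-\sigma)\,|P(\sigma)|^2+\sigma R(\sigma)^2=1 .
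\end{equation}
For $\Phi=1+\sigma$ one may take $R=(1+\sigma)/2$.
\end{Lemma}

\begin{proof}
The function $\sigma\Phi'/\Phi$ is bounded on $[0,\infty)$. Choose an integer $N\ge0$ with $2N+1+2\sigma\Phi'/\Phi>0$ there, and put $R=\sigma^N\Phi/\Phi(1)$. For $\Phi=1+\sigma$ we can take $N=0$. The polynomial $\sigma R^2$ is nonpositive for $\sigma\le0$, has positive derivative for $\sigma>0$, and equals $1$ at $\sigma=1$. Thus $(1-\sigma R^2)/(1-\sigma)$ is a polynomial that is positive on $\R$, and we write it as $|P|^2$.
\end{proof}

\section{Szeg\H{o} mapping on the sphere}\label{se3}

Write points of $S^n$ as $x=(t,y)\in\R\times\R^n$, so that $|y|^2=1-t^2$. Freezing the direction $\omega=y/|y|$ selects the meridian $(\cos\theta,\omega\sin\theta)$. We identify its plane with $\C$ and evaluate $q(e^{i\theta})$ there. By \eqref{2.1} the results for the different meridians form a single polynomial map
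\begin{equation}\label{3.1}
v_q(x)=\big(a(t),\,b(t)\,y\big),\qquad |v_q(x)|^2=\Phi(t).
\end{equation}
The reflection along $v_q$ is thus a rational orthogonal matrix with denominator $\Phi(t)$. In the plane of a meridian it acts by $\zeta\mapsto-\bar\zeta\,q(z)/q(1/z)$.

There is a variant when $a$ and $b$ are even. Write $x=(w,y)\in\C\times\R^{n-1}$ and put $t=|w|$ and $\sigma=|y|^2=1-t^2$. Then $a$, $b$ and $\Phi$ are polynomials in $\sigma$. Formula \eqref{3.1} again defines a polynomial map with $|v_q|^2=\Phi$, the real number $a$ being regarded as an element of $\C$.

Both denominators will be cleared by the following observation.

\begin{Lemma}\label{le3.1}
Let $v:S^n\to\R^{n+1}$ and $G:S^n\to S^n$ be polynomial maps. If $\ip{v}{G}=\lambda|v|^2$ for a polynomial $\lambda$, then
\begin{equation}\label{3.2}
F=G-2\lambda v
\end{equation}
is a polynomial map $S^n\to S^n$, and $F=s_vG$ wherever $v\ne0$.
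\end{Lemma}

\begin{proof}
We have $|F|^2=1-4\lambda\ip vG+4\lambda^2|v|^2=1$. The last assertion is the definition of $s_v$.
\end{proof}

The case \eqref{2.3a} gives Wood's maps.

\begin{Lemma}[{\cite[Theorem 1]{Wood}}]\label{le3.2}
Let $n\ge2$ be even and $j\ge1$. There are homogeneous polynomial maps $h_j^{\pm}:\R^n\to\R^n$ of degree $j$ such that $|h_j^\pm(y)|=|y|^j$ and the restriction of $h_j^\pm$ to $S^{n-1}$ has Brouwer degree $\pm j$.
\end{Lemma}

Explicitly, if $y=(y_1,y')$, then
\[
h_j^+(y)=\Big(\re\,(y_1+i|y'|)^j,\ \frac{y'}{|y'|}\,\im\,(y_1+i|y'|)^j\Big),
\]
which restricts to $v_{z^j}$ on $S^{n-1}$. The map $h_j^-$ is $h_j^+$ followed by a linear reflection.

\section{Polynomial self-maps: degree and parity}\label{se4}

\subsection{Maps of prescribed degree}\label{ss4.1}
In this subsection $n$ is even and $x=(t,y)$. We identify $\R^n$ with $\C^{n/2}$, so that its vectors can be multiplied by complex numbers.

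\begin{proof}[Proof of Theorem~\ref{th1.1}]
Composition with a linear reflection changes the sign of the Brouwer degree and preserves the algebraic degree. So for each $d\ge1$ it is enough to realize one of $\pm d$.

\emph{Odd $d$.} This is the known case \cite{Turiel}, and we include it for completeness. Take $A$ and $Q$ from Lemma~\ref{le2.1} with $\alpha=\beta=d$. By \eqref{2.4}, the map $(A(t),Q(t)h_d^+(y))$ takes $S^n$ into itself, and its algebraic degree is at most $2d-1$. The polynomial $A$ is an increasing homeomorphism of $[-1,1]$, and $Q$ has a continuous argument on $[-1,1]$. Hence this map is homotopic to the suspension of $h_d^+|_{S^{n-1}}$ and has degree $d$.

\emph{Even $d$.} Let $j=d-1$, and take $A$ and $Q$ from Lemma~\ref{le2.1} with $\alpha=j$ and $\beta=j+2$. They have degrees $2j+1$ and $j$. Put
\begin{equation}\label{4.1}
\xi=Q(t)\,h_j^-(y),\qquad G=\big(-A(t),\,(1+t)\,\xi\big).
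\end{equation}
Since $|h_j^-(y)|^2=(1-t^2)^j$, equation \eqref{2.4} gives
\[
|G|^2=A^2+(1-t)^j(1+t)^{j+2}|Q|^2=1 .
\]
Let $v=(1+t,y)$ be the vector \eqref{3.1} for $q=1+z$. Then
\[
|v|^2=2(1+t),\qquad \ip vG=(1+t)\big(\ip y\xi-A\big).
\]
Lemma~\ref{le3.1} applies with $2\lambda=\ip y\xi-A$ and yields the polynomial self-map
\begin{equation}\label{4.2}
F(t,y)=\Big(tA-(1+t)\ip y\xi,\ \ Ay+(1+t)\xi-\ip y\xi\,y\Big)
\end{equation}
of $S^n$. The vector $\xi$ has degree $2j$, so the algebraic degree of $F$ is at most $2j+2=2d$.

We compute $\deg F$ from the fixed points of $F$. Using $|y|^2=1-t^2$ in \eqref{4.2}, we find
\[
\ip{F(x)}{x}=A+\ip y\xi\big(-t(1+t)+(1+t)-(1-t^2)\big)=A(t).
\]
Thus $F(x)=x$ if and only if $A(t)=1$, that is, $t=1$. The north pole is the only fixed point.

Near this pole we use $y$ as a coordinate, and let $F'$ denote the last $n$ components of $F$. Then
\[
y-F'=-(1+t)\,\xi+\big(1-A+\ip y\xi\big)\,y .
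\]
As $y\to0$ we have $1-t=O(|y|^2)$, hence $1-A=O(|y|^{2j})$. Also $\xi=O(|y|^j)$. Since $2j+1\ge j+2$, it follows that
\begin{equation}\label{4.3}
y-F'=-2Q(1)\,h_j^-(y)+O(|y|^{j+2}).
\end{equation}
The leading term has norm $2|Q(1)|\,|y|^j$ with $Q(1)\ne0$, so it determines the local degree of $y-F'$ at $0$. Multiplication by the nonzero complex number $-2Q(1)$ preserves the orientation of $\C^{n/2}$. Therefore the fixed point has index $-j$, by Lemma~\ref{le3.2}.

By the Lefschetz--Hopf theorem \cite[Chapter VII]{Dold}, the indices of the fixed points add up to $1+(-1)^n\deg F$. As $n$ is even, we get $1+\deg F=-j$, and so $\deg F=-d$.
\end{proof}

\begin{Remark}\label{re4.1}
The denominator $1+t$ is what makes even degrees accessible. A suspension $(A(t),Q(t)h_d^+(y))$ would require $A^2+(1-t^2)^d|Q|^2=1$. For even $d$ both terms are nonnegative on the whole real line, which forces $A$ to be constant and $Q=0$. In \eqref{4.1} the two orders of contact, $j$ and $j+2$, are odd, and the reflection $s_v$, which is singular at the south pole, accounts for the change of parity.
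\end{Remark}

\subsection{Maps that are neither even nor odd}\label{ss4.2}
Now let $n\ge2$ be arbitrary, and write $x=(w,y)\in\C\times\R^{n-1}$ and $\sigma=|y|^2$. Let $u$ be the constant unit vector $(i,0)$. We first show that every denominator allowed in Lemma~\ref{le2.2} divides $G-u$ for some nonconstant polynomial self-map $G$.

\begin{Proposition}\label{pr4.2}
Let $\Phi$, $P$ and $R$ be as in Lemma~\ref{le2.2}, and put $\kappa=\im(P(\sigma)w)$. Then
\begin{equation}\label{4.4}
G=u+4\kappa R\,\big(-2\sigma R\,Pw,\ (1-2\sigma R^2)\,y\big)
\end{equation}
is a polynomial map $S^n\to S^n$. It is even, and $G-u$ is divisible by $\Phi(\sigma)$.
\end{Proposition}

\begin{proof}
Let $p=(Pw,0)$ and $r=(0,Ry)$. These vectors are orthogonal, and $|p|^2+|r|^2=1$ by \eqref{2.5}. So $p\pm r$ are unit vectors. From $\ip up=\kappa$ and $\ip ur=0$ we get
\[
s_{p-r}u=u-2\kappa(p-r),\qquad \ip{s_{p-r}u}{p+r}=\kappa\,(4|r|^2-1).
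\]
Hence
\[
s_{p+r}s_{p-r}u=u-8\kappa|r|^2p+4\kappa(1-2|r|^2)\,r .
\]
Since $|r|^2=\sigma R^2$, the right-hand side is $G$, and therefore $|G|=1$. The remaining claims are visible in \eqref{4.4}, because $\kappa$, $w$ and $y$ are odd, $\sigma$ is even, and $\Phi$ divides $R$.
\end{proof}

\begin{Theorem}\label{th4.3}
For every $n\ge2$ there are a polynomial map $F:S^n\to S^n$ and a point $x\in S^n$ such that $F(-x)\ne\pm F(x)$.
\end{Theorem}

\begin{proof}
Let $v=(1,y)$ be the vector attached to \eqref{2.3c}, so that $|v|^2=1+\sigma$. Take $G$ from Proposition~\ref{pr4.2} with $\Phi=1+\sigma$ and $R=(1+\sigma)/2$. Since $\ip vu=0$, we have
\[
\ip vG=4\kappa\sigma R\,\big(1-2\sigma R^2-2R\re(Pw)\big)=\lambda|v|^2,
\]
where
\begin{equation}\label{4.5}
\lambda=2\kappa\sigma\,\big(1-2\sigma R^2-2R\re(Pw)\big).
\end{equation}
By Lemma~\ref{le3.1}, $F=G-2\lambda v$ is a polynomial self-map of $S^n$.

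Choose $x=(w,y)$ with $\sigma>0$ small and with the argument of $w$ such that $P(\sigma)w=i\kappa$ and $\kappa>0$. By \eqref{4.4} and \eqref{4.5}, the first (complex) components of $F(x)$ and $F(-x)$ are $-\rho+i\tau$ and $\rho+i\tau$, where
\[
\rho=4\kappa\sigma(1-2\sigma R^2),\qquad \tau=1-8\kappa^2\sigma R^2 .
\]
For small $\sigma>0$ both $\rho$ and $\tau$ are positive. Hence $F(-x)\ne\pm F(x)$.
\end{proof}

\section{Approximation by polynomial maps}\label{se5}

In this section $n,k\ge2$, $m=k+1$, and $H:S^n\to S^k$ is a fixed nonconstant polynomial map. A polynomial map $f:S^n\to S^k$ gives a polynomial map $s_f=I-2ff^T$ from $S^n$ to $O(m)$. We shall show that such reflections generate enough orthogonal matrices. They only see $f$ up to sign, which is why Theorem~\ref{th4.3} is needed.

\begin{Lemma}\label{le5.1}
As $f$ ranges over the polynomial maps $S^n\to S^k$, the entries of the matrices $ff^T$ separate the points of $S^n$. Moreover, no nonzero tangent vector is annihilated by all of their differentials.
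\end{Lemma}

\begin{proof}
Let $x\ne\pm x'$, and let $\delta\in(0,\pi)$ be the spherical distance between $x$ and $x'$. Suppose that no map $f=H\circ O$ with $O\in O(n+1)$ separates them. The group $O(n+1)$ is transitive on pairs of points at distance $\delta$, so $HH^T$ takes equal values at any two such points. Since $n\ge2$, any two sufficiently close points have a common point at distance $\delta$ from both. Hence $HH^T$ is locally constant, and so is $H$. This is a contradiction.

Now let $x'=-x$. Precomposing the map in Theorem~\ref{th4.3} with a rotation, we obtain a polynomial self-map $F$ with $F(-x)\ne\pm F(x)$. By the previous paragraph, some $f=H\circ O\circ F$ separates $x$ and $-x$.

Finally, the differential of $H$ is nonzero on some unit tangent vector, and $O(n+1)$ is transitive on unit tangent vectors. So in any given nonzero tangent direction, some $f=H\circ O$ has derivative $\dot f\ne0$. The derivative of $ff^T$ is $\dot ff^T+f\dot f^T$. This matrix sends $f$ to $\dot f$, because $\ip{\dot f}{f}=0$, and hence it is nonzero.
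\end{proof}

We use Nachbin's theorem \cite{Nachbin} in the following form. Let $M$ be a compact smooth manifold and $r\ge1$. A subalgebra of $C^r(M)$ is dense if it contains the constants, separates points, and contains for each nonzero tangent vector a function whose differential does not annihilate it.

\begin{Proposition}\label{pr5.2}
Let $r\ge1$, let $\Gamma$ be the group of polynomial maps $S^n\to O(m)$, and let $\overline\Gamma$ be its closure in the Banach algebra $C^r(S^n,\R^{m\times m})$. Then $\exp X\in\overline\Gamma$ for every $X\in C^r(S^n,\so(m))$.
\end{Proposition}

\begin{proof}
The set $\overline\Gamma$ is a group, since inversion is transposition. Define
\[
\fg=\{X\in C^r(S^n,\so(m)):\ \exp(sX)\in\overline\Gamma\ \text{ for all }s\in\R\}.
\]
The formulas
\[
e^{X+Y}=\lim_{N\to\infty}\big(e^{X/N}e^{Y/N}\big)^N,\qquad
e^{[X,Y]}=\lim_{N\to\infty}\big(e^{X/N}e^{Y/N}e^{-X/N}e^{-Y/N}\big)^{N^2}
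\]
hold in every Banach algebra, and they show that $\fg$ is a closed Lie algebra. It contains the constant matrices in $\so(m)$, and it is invariant under conjugation by $\Gamma$. Put
\[
\cA=\{\varphi\in C^r(S^n):\ \varphi E\in\fg\ \text{ for every constant }E\in\so(m)\}.
\]
This is a closed subspace containing $1$. It is an algebra, because $[\varphi E,\psi E']=\varphi\psi[E,E']$ and commutators span $\so(m)$ when $m\ge3$. It suffices to prove that $\cA=C^r(S^n)$.

First, the entries of every $X\in\fg$ belong to $\cA$. To see this, let $e_1,\dots,e_m$ be the standard basis and $E_{ij}=e_ie_j^T-e_je_i^T$. The operator
\[
\pi_iX=\tfrac12\big(X-s_{e_i}Xs_{e_i}\big)
\]
preserves $\fg$, and it retains only row $i$ and column $i$ of $X$. Hence $X_{ij}E_{ij}=\pi_j\pi_iX\in\fg$ for $i\ne j$. Conjugating by permutation matrices, we conclude that $X_{ij}\in\cA$.

Next, let $f=(f_1,\dots,f_m):S^n\to S^k$ be polynomial. Then $s_f\in\Gamma$, so $s_fE_{12}s_f\in\fg$. The $(3,2)$ entry of this matrix is
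\[
(-2f_1f_3)(1-2f_2^2)-(-2f_2f_3)(-2f_1f_2)=-2f_1f_3 .
\]
Replacing $f$ by $Of$ with $O\in O(m)$, we see that $\ip fe\ip f{e'}\in\cA$ for every orthonormal pair $e,e'$. These products span the traceless quadratic forms in $f$. Since $|f|^2=1$, all entries of $ff^T$ lie in $\cA$.

By Lemma~\ref{le5.1} and Nachbin's theorem, $\cA$ is dense in $C^r(S^n)$. It is also closed, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1.2}]
Uniformly close maps into a sphere are homotopic, so (i) implies (ii).

Conversely, suppose that $f$ is homotopic to a polynomial map $g_0$. Subdividing a smooth homotopy, we obtain smooth maps $g_0,g_1,\dots,g_L=f$ with $\ip{g_{l-1}}{g_l}>0$ everywhere. Let $\theta_l=\arccos\ip{g_{l-1}}{g_l}$ and
\[
X_l=\frac{\theta_l}{\sin\theta_l}\,\big(g_lg_{l-1}^T-g_{l-1}g_l^T\big).
\]
The quotient $\theta/\sin\theta$ is a smooth function of $\cos\theta\in(0,1]$, so $X_l$ is a smooth map into $\so(m)$. The matrix $\exp X_l$ is the rotation through $\theta_l$ in the plane of $g_{l-1}$ and $g_l$, and it sends $g_{l-1}$ to $g_l$. Hence
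\[
f=\gamma g_0,\qquad \gamma=\exp X_L\cdots\exp X_1 .
\]
By Proposition~\ref{pr5.2}, for every $r$ the map $\gamma$ is a $C^r$ limit of polynomial maps $\gamma_\nu:S^n\to O(m)$. The maps $\gamma_\nu g_0$ are polynomial, take values in $S^k$, and converge to $f$ in $C^r$. Since $r$ is arbitrary, (i) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co1.3}]
In each case there is a nonconstant polynomial map, namely the inclusion or the Hopf map. By Theorem~\ref{th1.2} it remains to find a polynomial map in every homotopy class.

For $k>n$ every map is homotopic to a constant. For $k=n$ the classes are determined by the degree. Degree zero is realized by a constant, and the other degrees are given by Lemma~\ref{le3.2} for odd $n$ and by Theorem~\ref{th1.1} for even $n$. Finally, $\pi_3(S^2)$ is generated by the Hopf map, which is quadratic. Precomposing it with polynomial self-maps of $S^3$ of all degrees gives all classes.
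\end{proof}

\section{Explicit examples}\label{se6}

\subsection{Example 1: a map of degree two}\label{ss6.1}
For $\alpha=1$ and $\beta=3$, Lemma~\ref{le2.1} gives
\[
A(t)=\frac{(1+t)^3}{4}-1,\qquad Q(t)=\frac{t+2+i\sqrt3}{4},
\]
and \eqref{2.4} reduces to $8-(1+t)^3=(1-t)\big((t+2)^2+3\big)$. On
\[
S^2=\{(t,y)\in\R\times\C:\ t^2+|y|^2=1\}
\]
we can take $h_1^-(y)=\bar y$. Formula \eqref{4.2} then becomes
\begin{equation}\label{6.1}
F(t,y)=\Big(tA-(1+t)\re(Q\bar y^2),\ \ Ay+(1+t)Q\bar y-y\re(Q\bar y^2)\Big).
\end{equation}
This is a self-map of $S^2$ of Brouwer degree $-2$, given by polynomials of degree $4$. Changing the sign of its first component gives degree $2$. The same $A$ and $Q$ work on every even-dimensional sphere, with $h_1^-$ any linear reflection of $\R^n$.

\subsection{Example 2: a map without parity}\label{ss6.2}
For $\Phi=1+\sigma$, Lemma~\ref{le2.2} gives
\[
R(\sigma)=\frac{1+\sigma}{2},\qquad P(\sigma)=\frac{2\sigma+3+i\sqrt7}{4},
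\]
and \eqref{2.5} reduces to $4-\sigma(1+\sigma)^2=(1-\sigma)(\sigma^2+3\sigma+4)$. Inserting these into \eqref{4.4} and \eqref{4.5}, we obtain the map $F=G-2\lambda\,(1,y)$ of Theorem~\ref{th4.3}. Its algebraic degree is at most $12$, and the formula is the same in every dimension $n\ge2$. In particular, it gives a polynomial self-map of $S^3$ that is not the restriction of any homogeneous polynomial map.

\end{document}
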